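\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\res}{\mathrm{res}}

\title{\bf Potential level-lowering and change of weight\\ for reductive groups}
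\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a level-lowering theorem of Skinner--Wiles type for every connected reductive group over every number field. It applies to all mod $\ell$ Hecke eigensystems, including torsion ones, and to all primes $\ell$. An Iwahori level at a place $w$ with $N(\p_w)\equiv 1 \pmod \ell$ becomes hyperspecial after a base change of $\ell$-power degree. We also treat the places above $\ell$, for groups unramified there. Over one fixed layer of the cyclotomic $\Z_\ell$-extension, the base change of every eigensystem occurs in every Serre weight with the right central character. In particular, every regular algebraic cusp form on $\GL(n)$ over any number field is potentially congruent to a class of level one and weight zero. As a local application we obtain crystalline lifts of all regular Hodge types allowed by the determinant. The proofs combine the Smith theory of Treumann and Venkatesh with a construction of Galois-stable hyperspecial subgroups having few fixed points.
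\footnote{\emph{2020 Mathematics Subject Classification}: 11F33, 11F75, 11F80, 20G25}
\end{abstract}

\section{Introduction}

Let $\ell$ be a prime, possibly $2$. We put $k=\bar\F_\ell$ and fix an isomorphism $\bar\Q_\ell\simeq\C$.

\medskip

\noindent Suppose a mod $\ell$ Hecke eigensystem occurs at some level and in some weight. One would like to know at which other levels and weights it occurs. For $\GL_2$ over $\Q$ this is the passage from the weak to the strong form of Serre's conjecture, and the main step for the level is Ribet's theorem [Rib]. Skinner and Wiles [SW] found that the problem becomes easier if one allows a solvable base change, and that this \emph{potential} version is often all that a modularity proof needs.

Their argument was adapted to unitary groups in [CHT] and to $\GSp_4$ by Sorensen [Sor]. He starts from a form which is Iwahori-spherical at a place $w$ with $N(\p_w)\equiv1\pmod\ell$, and finds a congruent form which is a tamely ramified principal series at $w$. The removal of $w$ from the level is left conditional on strong cyclic base change. This method needs eigensystems that lift to characteristic zero, and it needs base change for the group in question with control at the ramified places.

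Later work has followed two lines. Automorphy lifting theorems give level-lowering and change of weight for unitary groups and $\GSp_4$, when the residual Galois representation has large image [Gee], [GG], [BGGT]. They also underlie the known cases of the weight part of Serre's conjecture [GHS], such as rank two [GLS], rank three [BLL], and generic tame representations [LLLM]. The geometry of Shimura varieties gives versions of the principles of Mazur and Ribet for particular groups [Hel], [Boy], [vH], [Wan], [Fu]. Both lines depend on Galois representations, and neither applies to a general group or a general number field.

\medskip

\noindent In this paper we treat the potential problem for an arbitrary connected reductive group $G$ over an arbitrary number field $F$. Our two main theorems use no Galois representations and no trace formula.

We need some terminology, which is made precise in Section 3. A \emph{level} is a compact open subgroup $K=K_\ell\times\prod_{v\nmid\ell}K_v$ of $G(\A_F^f)$. A \emph{weight} is a finite-dimensional smooth representation $V$ of $K_\ell$ over $k$. A system of Hecke eigenvalues $\theta$ \emph{occurs} at level $K$ in weight $V$ if it appears in the cohomology, in some degree, of the corresponding congruence subgroups with coefficients in $V$. It need not lift to characteristic zero. For a finite extension $E/F$, the usual rule on Satake parameters defines an eigensystem $\theta_E$ for $G$ over $E$. An \emph{$\ell$-extension} is a finite Galois extension of $\ell$-power degree. Finally, $h$ is the largest Coxeter number of a simple factor of $G$ over $\bar F$, with $h=1$ for a torus.

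\begin{thmA}
Let $\theta$ occur at level $K$ in weight $V$. Let $\Sigma$ be a finite set of finite places $w$, each satisfying:
\begin{itemize}
\item $G$ is unramified at $w$, and $K_w$ is an Iwahori subgroup,
\item $N(\p_w)\equiv1\pmod\ell$.
\end{itemize}
Let $R$ consist of the places above $\ell$ and the finite places $v\notin\Sigma$ where $K_v$ is not hyperspecial. Let $E/F$ be any $\ell$-extension which is totally split at $R$ and has ramification index greater than $h$ at each $w\in\Sigma$. Then $\theta_E$ occurs in weight $V^{\boxtimes[E:F]}$, at a level which is the same as $K$ above $R$ and is hyperspecial at all other places, including those above $\Sigma$.

Such extensions $E$ exist. They can be taken split at infinity, linearly disjoint from any given finite extension, and cyclic of degree $\ell$ if $\ell>h$.
\end{thmA}

\noindent For $\GSp_{2n}$ one has $h=2n$. So under the hypotheses of [Sor, Theorem A], one cyclic extension of degree $\ell$ lowers the level, unconditionally. For groups which are compact at infinity modulo the center, such as those of [Sor], the resulting class lifts to an automorphic representation when the level is sufficiently small (Corollary 2).

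The numerical conditions are essentially forced for $\ell$-extensions. If $N(\p_w)\not\equiv1$, every $\ell$-extension is unramified at $w$. Also, a regular unipotent element of $\GL_n(k)$ has order at least $n=h$, so an extension which kills such monodromy has ramification index at least $h$.

\medskip

\noindent At the places above $\ell$ we prove more. Assume $G$ is unramified at these places, and fix reductive models there. A \emph{Serre weight} is an irreducible $k$-representation of $\prod_{v|\ell}G(\F_v)$. Let $C_F$ be the finite group of central elements of $G(F\otimes\Q_\ell)$ of order prime to $\ell$. An eigensystem which occurs at all does so with some \emph{central character} $\omega:C_F\to k^*$. Let $\Q_m$ be the layer of degree $\ell^m$ in the cyclotomic $\Z_\ell$-extension $\Q_\infty$ of $\Q$, and put $F_m=F\Q_m$.

\begin{thmB}
There is an integer $m_0$, depending only on $h$ and on the fields $F_v$ for $v|\ell$, with the following property. Let $\theta$ occur at level $K_\ell K^\ell$, with $K_\ell$ arbitrary, in an arbitrary weight, and with central character $\omega$. Let $m\geq m_0$, and let $K'^\ell$ be a Galois-stable level away from $\ell$ over $F_m$ whose group of fixed points is $K^\ell$. Then $\theta_{F_m}$ occurs at level
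$$
G(\OO_{F_m}\otimes\Z_\ell)\times K'^\ell
$$
in every Serre weight with central character $\omega\circ N_{F_m/F}$. If $\ell>2h^2$ and $\ell$ is unramified in $F$, one can take $m_0=2$.
\end{thmB}

\noindent Note that $m_0$ does not depend on $\theta$. If the center of $G$ is a split torus, an eigensystem has only one central character, and the theorem determines the set of Serre weights of $\theta_{F_m}$ completely. For $\GL_2$ it is known that locally semisimple Galois representations have all possible weights over a sufficiently ramified field [Sch], [GLS]. Theorem B has no semisimplicity or genericity hypothesis, and it includes the weights outside the lowest alcove.

The two theorems can be combined. If $G$ has a reductive model over $\OO_F$, we say that $\theta_E$ has \emph{level one and weight zero} if it occurs at level $G(\hat\OO_E)$ with trivial coefficients.

\begin{thmC}
Let $F$ be any number field.
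\begin{itemize}
\item[(a)] Let $G$ be reductive over $\OO_F$. Let $\theta$ occur at level $K$, in any weight, with central character $\omega=1$. Assume that for each $w\nmid\ell$, either $K_w=G(\OO_w)$, or $K_w$ is an Iwahori subgroup and $N(\p_w)\equiv1\pmod\ell$. Then $\theta_E$ has level one and weight zero for some $\ell$-extension $E/F$.
\item[(b)] Let $\theta$ be the mod $\ell$ eigensystem of any regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$. Then $\theta_E$ has level one and weight zero for some $E$ obtained from $F$ by a finite tower of cyclic extensions.
\end{itemize}
\end{thmC}

\noindent The congruence in (a) is automatic if $F$ contains the $\ell$th roots of unity, for instance if $\ell=2$.

Theorem B also has a purely local consequence. Let $M/\Q_\ell$ be finite and put $M_m=M\Q_m$. A \emph{regular Hodge type} for $M_m$ is a collection $H=(H_\tau)$ of sets of $n$ distinct integers, indexed by the embeddings $\tau:M_m\to\bar\Q_\ell$. Write $|H_\tau|$ for the sum of the elements of $H_\tau$.

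\begin{thmD}
Assume $\ell\nmid2n$. There is an $m_0=m_0(M,n)$ such that the following holds for all $m\geq m_0$, all continuous $\bar\rho:\Gal(\bar M/M)\to\GL_n(k)$, and all regular Hodge types $H$ for $M_m$. The restriction of $\bar\rho$ to $\Gal(\bar M/M_m)$ has a crystalline lift of type $H$ if and only if its determinant has a crystalline lift with Hodge--Tate weights $(|H_\tau|)$. If $M/\Q_\ell$ is unramified and $\ell>2n^2$, one can take $m_0=2$.
\end{thmD}

\noindent All of these results are potential ones. We do not prove an analogue of Ribet's theorem over $F$ itself. For general $G$ we keep the two hypotheses on $w$ made in [Sor], since removing them would call for base change of degree prime to $\ell$.

\medskip

\noindent Here is the idea. Treumann and Venkatesh [TV] used Smith theory to construct mod $\ell$ base change along cyclic extensions of degree $\ell$. Clozel [Cl2] had treated definite quaternion algebras in the cyclotomic tower. The method sends an eigensystem of level $K'\cap G(\A_F^f)$ to one of level $K'$, where $K'$ is a Galois-stable level over $E$. Now the cohomology over $E$ depends only on the conjugacy class of $K'$, while the group of fixed points depends on $K'$ itself. So we look for Galois-stable hyperspecial subgroups with \emph{few} fixed points.

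For example, let $E/F$ be a ramified extension of local fields. The stabilizer of the lattice $\OO_E\oplus\varpi_E\OO_E$ is hyperspecial in $\GL_2(E)$, and it meets $\GL_2(F)$ in an Iwahori subgroup. It is well known that parahoric subgroups can be described in this way; see for instance [PR]. This leads to Theorem A. For a wildly ramified extension, the Galois group also fixes points of the building over $E$ which lie outside the building over $F$ [Tit, 2.6.1]. We construct such a point whose stabilizer in $G(F)$ is pro-$\ell$ modulo the center. A pro-$\ell$ level cannot distinguish between weights, and this leads to Theorem B.

Section 2 contains these local constructions, and Section 3 sets up the cohomology. Section 4 follows [TV] closely. We give a full proof there, because we need non-trivial weights and levels which are not neat. Theorems A, B and C are proved in Section 5, and Theorem D in Section 6.

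\section{Galois-stable hyperspecial subgroups}

The notation of this section is local. Let $F$ be a finite extension of $\Q_p$ and let $E/F$ be a finite Galois extension, with group $\Gamma$ and ramification index $e$. Let $\varpi$ be a uniformizer of $E$, and $\F_E$ its residue field. Let $G$ be a connected reductive group scheme over $\OO_F$, with Lie algebra $\g$. Choose a maximal torus and a Borel subgroup $T\subset B$ over $\OO_F$, and let $U^-$ be the unipotent radical of the opposite Borel subgroup. Let $I\subset G(\OO_F)$ be the Iwahori subgroup defined by $B$.

Roots always mean absolute roots. We write $Q^\vee$ for the coroot lattice and $\rho^\vee$ for half the sum of the positive coroots. Thus $1\leq\langle\alpha,\rho^\vee\rangle\leq h-1$ for every positive root $\alpha$.

\subsection{A criterion for normalizing the Iwahori subgroup}

For $x\in G(E)$, let $\|x\|$ be the least $a\geq0$ with $\Ad(x)\g(\OO_E)\subset\varpi^{-a}\g(\OO_E)$. This function is subadditive and vanishes on $G(\OO_E)$. For a cocharacter $\xi$ of $T$ over $E$ we have $\|\xi(\varpi)\|=\max_\alpha|\langle\alpha,\xi\rangle|$. Given a cocharacter $\mu$ of $T$ defined over $F$, we write
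$$
x^\mu=\mu(\varpi)\,x\,\mu(\varpi)^{-1}.
$$

\begin{lem}
Let $d\geq1$, and suppose $d\leq\langle\alpha,\mu\rangle\leq e-d$ for all positive roots $\alpha$.
\begin{itemize}
\item[(a)] If $x\in I$, then $x^\mu$ lies in $G(\OO_E)$ and its reduction lies in $T(\F_E)$.
\item[(b)] Let $x\in G(F)$ lie in some $G(E)$-conjugate of $G(\OO_E)$, and suppose $\|x^\mu\|<2d$. Then $x$ normalizes $I$, and $x^e\in I$.
\end{itemize}
\end{lem}

\begin{proof}
Both statements can be checked after replacing $F$ and $E$ by their composita with an unramified extension of $F$. So we may assume $T$ is split. Put $\varphi(\alpha,m)=em+\langle\alpha,\mu\rangle$ for a root $\alpha$ and $m\in\Z$. By hypothesis $|\varphi(\alpha,m)|\geq d$. Moreover, $I$ is generated by $T(\OO_F)$ and the root elements $u_\alpha(a)$ with $\varphi(\alpha,v_F(a))>0$. We have $u_\alpha(a)^\mu=u_\alpha(a')$, where $v_E(a')=\varphi(\alpha,v_F(a))$. This proves (a).

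For (b), use the Iwahori--Bruhat decomposition [IM] to write $x\in InI$ with $n=\nu(\varpi_F)\dot w$. Here $\nu\in X_*(T)$, and $\dot w\in G(\OO_F)$ represents an element $w$ of the Weyl group. Put
$$
\xi=e\nu+\mu-w\mu.
$$
Then $n^\mu\in\xi(\varpi)G(\OO_E)$, so by (a) we have $x^\mu\in G(\OO_E)\xi(\varpi)G(\OO_E)$. Hence $|\langle\alpha,\xi\rangle|<2d$ for all $\alpha$. Conjugation by $n$ takes a root element indexed by $(\alpha,m)$ to one indexed by $(w\alpha,m+\langle w\alpha,\nu\rangle)$, and
$$
\varphi(w\alpha,m+\langle w\alpha,\nu\rangle)-\varphi(\alpha,m)=\langle w\alpha,\xi\rangle.
$$
So the sign of $\varphi$ is preserved. Therefore $n$ normalizes $I$, and $x\in nI$.

The homomorphism $G(E)\to X_*(T)/Q^\vee$ which kills $G(\OO_E)$ and sends each $\xi'(\varpi)$ to $\xi'$ is trivial on $x$, by hypothesis. It is therefore trivial on $x^\mu$. Thus $\xi\in Q^\vee$, and so $e\nu\in Q^\vee$. The stabilizer of $I$ in the extended affine Weyl group maps isomorphically onto $X_*(T)/Q^\vee$, with $n$ mapping to $\nu$. It follows that $n^e\in T(\OO_F)$ and $x^e\in I$.
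\end{proof}

\subsection{Iwahori subgroups as fixed points}

\begin{prop}
Suppose $e>h$. There is a cocharacter $\mu$ of $T$ over $F$, independent of $E$, with the following property. The group $K'=\mu(\varpi)^{-1}G(\OO_E)\mu(\varpi)$ is $\Gamma$-stable, $I$ is a normal subgroup of $K'^\Gamma$, and the finite group $K'^\Gamma/I$ has exponent dividing $e$.
\end{prop}

\begin{proof}
Each class of the coweight lattice modulo $Q^\vee$ has a unique dominant representative $\nu$ with $\langle\alpha,\nu\rangle\leq1$ for all roots $\alpha$. Take the representative of $-\rho^\vee$, and put $\mu=\rho^\vee+\nu\in Q^\vee$. By uniqueness $\mu$ is defined over $F$. For positive $\alpha$ we have $1\leq\langle\alpha,\mu\rangle\leq h\leq e-1$. The group $K'$ does not depend on the choice of $\varpi$, so it is $\Gamma$-stable. Now apply Lemma 1 with $d=1$.
\end{proof}

\subsection{Wild ramification}

We now take $p=\ell$. Let $C$ be the group of central elements of $G(F)$ of finite order prime to $\ell$. It is a finite subgroup of $T(\OO_F)$. We write $\Gamma_t$ for the ramification groups in the lower numbering.

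\begin{prop}
Suppose $\Gamma=\Gamma_{2h}$ and $e\geq2h^2$. There is an element $y\in G(E)$ such that $K'=yG(\OO_E)y^{-1}$ has the following properties:
\begin{itemize}
\item[(a)] $K'$ is $\Gamma$-stable, and the map $r:K'\to G(\F_E)$ given by $r(x)=y^{-1}xy \bmod\varpi$ satisfies $r(\gamma x)=r(x)$ for all $\gamma\in\Gamma$.
\item[(b)] $K'^\Gamma=C\times U$, where $U$ is an open pro-$\ell$ subgroup of $G(F)$.
\end{itemize}
\end{prop}

\begin{proof}
The extension $E/F$ is totally ramified, and $e$ is a power of $\ell$. Put $\lambda=2\rho^\vee$ and $\mu=h\lambda$. For positive $\alpha$,
$$
2\leq\langle\alpha,\lambda\rangle\leq2h-2,\qquad 2h\leq\langle\alpha,\mu\rangle\leq e-2h.
$$
So Lemma 1 applies to $\mu$ with $d=2h$. Choose $u\in U^-(\OO_F)$ whose reduction $\bar u$ is regular unipotent. This means that its coordinate at each negative simple root is nonzero. Define
$$
y=\mu(\varpi)^{-1}\,u\,\lambda(\varpi)^{-1}.
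$$

(a) Let $\gamma\in\Gamma$ and put $\epsilon=\varpi/\gamma(\varpi)$. Then $\epsilon\equiv1\pmod{\varpi^{2h}}$, and
$$
c_\gamma:=y^{-1}\gamma(y)=\lambda(\varpi)\big(u^{-1}\mu(\epsilon)u\big)\lambda(\varpi)^{-1}\cdot\lambda(\epsilon).
$$
The element $u^{-1}\mu(\epsilon)u$ lies in the principal congruence subgroup of level $\varpi^{2h}$. That subgroup is the product of its intersections with $T$ and with the two opposite unipotent radicals. Conjugation by $\lambda(\varpi)$ lowers the valuation of a root coordinate by at most $2h-2$. Hence $c_\gamma\in G(\OO_E)$ and $c_\gamma\equiv1\pmod\varpi$. For $x\in K'$ we have
$$
y^{-1}\gamma(x)y=c_\gamma\,\gamma(y^{-1}xy)\,c_\gamma^{-1}.
$$
Since $\Gamma$ acts trivially on $\F_E$, this proves (a).

(b) Let $s\in K'^\Gamma=K'\cap G(F)$ have finite order prime to $\ell$. We claim that $s$ is central. To prove this we may make an unramified extension and assume $T$ is split. Write $s=yzy^{-1}$ with $z\in G(\OO_E)$. Then
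$$
s^\mu=u\,\lambda(\varpi)^{-1}z\,\lambda(\varpi)\,u^{-1},
$$
so $\|s^\mu\|\leq4h-4<2d$. Lemma 1(b) gives $s^e\in I$. As the order of $s$ is prime to $e$, we get $s\in I$. By Lemma 1(a), $s^\mu$ is integral, with reduction $\bar t\in T(\F_E)$.

The element $z_1=u^{-1}s^\mu u=\lambda(\varpi)^{-1}z\lambda(\varpi)$ therefore preserves both lattices $\Lambda=\g(\OO_E)$ and $\Lambda'=\Ad(\lambda(\varpi))^{-1}\Lambda$. Let $\g_i$ be the weight spaces of $\lambda$. The image of $\Lambda\cap\varpi^j\Lambda'$ in $\g(\F_E)$ is $\bigoplus_{i\geq j}\g_i(\F_E)$. So the reduction $\bar z_1$ preserves this filtration. The filtration is preserved by $B(\F_E)$, and by no non-trivial element of the Weyl group. By the Bruhat decomposition, $\bar z_1=\bar u^{-1}\bar t\bar u$ lies in $B(\F_E)$.

Now $\bar u^{-1}\bar t\bar u\bar t^{-1}$ lies in both $B$ and $U^-$, so $\bar t$ commutes with $\bar u$. Looking at the simple root coordinates of $\bar u$, we find $\alpha(\bar t)=1$ for all simple $\alpha$. Thus the Teichm\"uller lift $t\in T(\OO_E)$ of $\bar t$ is central. The element $s^\mu t^{-1}$ has order prime to $\ell$ and lies in the kernel of reduction, which is pro-$\ell$. Hence $s^\mu=t$, and $s=t$ is central.

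The group $K'^\Gamma$ is compact and open in $G(F)$, and contains $C$. It has an open pro-$\ell$ subgroup, so its Sylow subgroups at primes other than $\ell$ are finite. By the claim they lie in $C$. Therefore $K'^\Gamma=C\times U$ for a Sylow pro-$\ell$ subgroup $U$.
\end{proof}

\section{Modular forms and Hecke algebras}

From now on $F$ is a number field and $G$ is a connected reductive group over $F$, with center $Z$. Put $G_\infty=G(F\otimes\R)$, and let $G_\infty^\circ$ be its identity component.

\subsection{Mod $\ell$ modular forms on $G$}

For a level $K$ we consider
$$
Y_K=G(F)\backslash G(\A_F)/K.
$$
We do \emph{not} divide by a maximal compact subgroup of $G_\infty$. As a result $K$ acts freely on $G(F)\backslash G(\A_F)$, and $Y_K$ is a manifold for every $K$, neat or not. It is a finite disjoint union of quotients of $G_\infty$ by arithmetic groups.

A weight $V$ is viewed as a representation of $K$ through $K_\ell$. It defines a local system on $Y_K$, whose cohomology we denote by $H^*(K,V)$. This is computed by the complex $\mathcal C(K,V)$ of $V$-valued functions $f$ on the singular simplices $s$ of $G(\A_F)$ such that
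$$
f(gsx)=x^{-1}f(s),\qquad g\in G(F),\ x\in K.
$$
If $K$ is neat, $Y_K$ is a bundle with compact fibers over a locally symmetric space, so it has the homotopy type of a finite complex [BS]. By the Hochschild--Serre spectral sequence, $H^*(K,V)$ is finite-dimensional for all $K$.

Let $S$ be a finite set of places containing those above $\ell$ and $\infty$, such that $K_v=G(\OO_v)$ is hyperspecial for $v\notin S$. Let $\T_F$ be the commutative algebra of compactly supported $K^S$-biinvariant functions $G(\A_F^S)\to\F_\ell$. It acts on $\mathcal C(K,V)$ by
$$
(\phi f)(s)=\sum_{x\in G(\A_F^S)/K^S}\phi(x)f(sx).
$$
An \emph{eigensystem} is a ring homomorphism $\theta:\T_F\to k$. We enlarge $S$ whenever convenient, and restrict $\theta$ accordingly. We say $\theta$ \emph{occurs} in a finite-dimensional $k\otimes\T_F$-module if its generalized eigenspace is nonzero. Taking generalized eigenspaces is an exact functor.

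Our choice of $Y_K$ gives the usual eigensystems. To see this, let $\mathcal A(K,V)$ be the space of functions $f:G(\A_F)/G_\infty^\circ\to V$ with $f(gx)=x^{-1}f(g)$ for $x\in K$. By Shapiro's lemma, $H^*(G(F),\mathcal A(K,V))$ is the sum of the cohomology groups of the congruence subgroups of level $K$, with coefficients in $V$. It is finite-dimensional in each degree. For neat $K$ it is the cohomology of the locally symmetric space.

\begin{lem}
$\theta$ occurs in $H^*(K,V)$ if and only if it occurs in $H^a(G(F),\mathcal A(K,V))$ for some $a$.
\end{lem}

\begin{proof}
Consider the covering $G(\A_F)/K\to Y_K$, which has group $G(F)$. Left translation identifies each component of $G(\A_F)/K$ with $G_\infty^\circ$, uniquely up to homotopy. So the spectral sequence of the covering reads
$$
E_2^{a,b}=H^a(G(F),\mathcal A(K,V))\otimes H^b(G_\infty^\circ,k)\Longrightarrow H^{a+b}(K,V),
$$
with $\T_F$ acting on the first factor. One implication follows at once. For the other, let $a$ be the least degree in which $\theta$ occurs. Then the $\theta$-part of $E_2^{a,0}$ survives.
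\end{proof}

\subsection{Change of level}

Recall that $C_F$ is the group of elements of $Z(F\otimes\Q_\ell)$ of finite order prime to $\ell$. The next lemma is standard.

\begin{lem}
Let $K_1$ be a level which is a normal subgroup of $K$.
\begin{itemize}
\item[(a)] If $\theta$ occurs in $H^*(K,V)$, then it occurs in $H^*(K_1,V)$.
\item[(b)] The converse holds if $K/K_1$ is an $\ell$-group.
\item[(c)] Fix $K^\ell$ and $\omega:C_F\to k^*$. Let $U$ be an open pro-$\ell$ subgroup of $G(F\otimes\Q_\ell)$, and let $V\neq0$ be a weight of $C_F\times U$ on which $C_F$ acts by $\omega$. Whether $\theta$ occurs in $H^*(C_FUK^\ell,V)$ is independent of $U$ and $V$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the spectral sequence
$$
E_2^{a,b}=H^a(K/K_1,H^b(K_1,V))\Longrightarrow H^{a+b}(K,V).
$$
For (b), take the least $b$ such that $\theta$ occurs in $H^b(K_1,V)$. An $\ell$-group has nonzero invariants on every nonzero $k$-representation. So $\theta$ occurs in $E_2^{0,b}$, and this part survives by minimality.

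For (c), let $U_1\subset U$ be any open subgroup. It contains an open subgroup which is normal in $U$. So by (a) and (b) we may replace $U$ by $U_1$. Given two pairs $(U,V)$ and $(U',V')$, choose $U_1\subset U\cap U'$ acting trivially on $V$ and $V'$. Both weights then become sums of copies of $\omega$.
\end{proof}

\begin{df}
We say $\theta$ occurs with tame level $K^\ell$ and central character $\omega$ if it occurs in the spaces of Lemma 3(c).
\end{df}

\noindent If $\theta$ occurs in some $H^*(K,V)$, then this holds for at least one $\omega$. Indeed, by (a) it occurs in $H^*(UK^\ell,k)$ for a small $U$, and
$$
H^*(UK^\ell,k)={\bigoplus}_\omega H^*(C_FUK^\ell,\omega).
$$

Suppose $Z$ is a split torus. Then $Z(\A_F)$ acts on $H^*(UK^\ell,k)$ by translation, through a finite quotient of $Z(F)\backslash Z(\A_F)$. The group $Z(\A_F^S)$ surjects onto this quotient, and it acts by Hecke operators. So $Z(\A_F)$ acts on each $\theta$-eigenvector by a character $\chi_\theta$ which is determined by $\theta$. In this case $\omega=\chi_\theta^{-1}|_{C_F}$ is unique.

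\subsection{Hecke algebras under base change}

Let $E/F$ be a finite extension, unramified outside $S$. For $v\notin S$ choose a Borel subgroup of $G$ over $\OO_v$, with maximal torus $T$ and unipotent radical $U^+$. We use the unnormalized Satake transform
$$
\Sat\phi(t)=\sum_{u\in U^+(F_v)/U^+(\OO_v)}\phi(tu).
$$
It is a homomorphism from the spherical Hecke algebra to the group ring of $T(F_v)/T(\OO_v)$. It is triangular in the usual bases, and its diagonal entries are powers of the residue characteristic $p$. In particular it is injective modulo $\ell$. The same holds over $E_v=E\otimes_FF_v$.

The base change homomorphism $b$ is characterized by
\begin{equation}\label{bc}
\Sat(b\phi)=N_*(\Sat\phi),
\end{equation}
where $N:T(E_v)\to T(F_v)$ is the norm. The normalizing factors play no role, since $\delta_{B(E_v)}=\delta_{B(F_v)}\circ N$. By triangularity $b$ is defined over $\Z[1/p]$. We obtain $b:\T_E\to\T_F$, and we put
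$$
\theta_E=\theta\circ b.
$$
This is transitive in towers. If $Z$ is a split torus and both $\theta$ and $\theta_E$ occur, then \eqref{bc} gives $\chi_{\theta_E}=\chi_\theta\circ N_{E/F}$.

Now let $E/F$ be cyclic of degree $\ell$, with generator $\sigma$. Let $J$ be one of $G$, $T$, $U^+$, and let $v\notin S$. Then $H^1(\langle\sigma\rangle,J(\OO_{E_v}))$ is trivial. This is clear if $v$ splits, and follows from Lang's theorem and Hensel's lemma if $v$ is inert. Hence
\begin{equation}\label{lang}
\big(J(E_v)/J(\OO_{E_v})\big)^\sigma=J(F_v)/J(\OO_v).
\end{equation}
For a $\sigma$-invariant function $\phi$ on the points of $G$ or $T$ over $\A_E^S$, let $\Br(\phi)$ be its restriction to the points over $\A_F^S$. This is the Brauer homomorphism of [TV]. It kills every trace $\sum_j\sigma^j\psi$.

\begin{lem}
For $\phi\in\T_E$ we have $\Br\big(\prod_{j=0}^{\ell-1}\sigma^j\phi\big)=b\phi$.
\end{lem}

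\begin{proof}
Modulo $\ell$, the sum of a $\sigma$-invariant function over a set equals its sum over the fixed points. By \eqref{lang} for $U^+$, this shows that $\Sat$ commutes with $\Br$. It also commutes with $\sigma$ and with products. Write $\Sat\phi=\sum_ta_t[t]$ with $a_t\in\F_\ell$. In the expansion of $\prod_j\sigma^j(\Sat\phi)$, the terms indexed by non-constant tuples $(t_0,\dots,t_{\ell-1})$ are permuted freely by $\sigma$. They add up to a trace. So
$$
\Sat\,\Br\Big(\prod_j\sigma^j\phi\Big)=\sum_ta_t^\ell\,[Nt]=N_*(\Sat\phi).
$$
The lemma follows from \eqref{bc} and the injectivity of $\Sat$.
\end{proof}

\section{Base change modulo $\ell$}

Let $E/F$ be an $\ell$-extension with group $\Gamma$. Let $K'$ be a $\Gamma$-stable level for $G$ over $E$, and let $K=K'^\Gamma$, which is a level over $F$. For a weight $W$ of $K'$ we put
$$
N_\Gamma W={\bigotimes}_{\gamma\in\Gamma}W\circ\gamma.
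$$
For a power $q$ of $\ell$, let $W^{(q)}$ be the extension of scalars of $W$ along the automorphism $a\mapsto a^q$ of $k$. Since $\T_F$ has coefficients in $\F_\ell$, an eigensystem $\theta$ occurs in weight $W$ if and only if $\theta^q:\phi\mapsto\theta(\phi)^q$ occurs in weight $W^{(q)}$.

\begin{thm}
Suppose $\theta$ occurs in $H^*(K,W|_K)$.
\begin{itemize}
\item[(a)] $\theta_E$ occurs in $H^*(K',N_\Gamma W)$.
\item[(b)] Suppose $x$ and $\gamma x$ act by the same operator on $W$, for all $x\in K'$ and $\gamma\in\Gamma$. Then $\theta_E$ occurs in $H^*(K',W^{(q)})$, where $q=[E:F]$.
\end{itemize}
\end{thm}

\noindent For constant coefficients and small level, this is the cyclic base change of [TV].

We first reduce to degree $\ell$. Choose a normal subgroup $\Gamma_1\subset\Gamma$ of index $\ell$, and an element $\tilde\sigma\notin\Gamma_1$. Put $F_1=E^{\Gamma_1}$ and $W_1=\bigotimes_{j=0}^{\ell-1}W\circ\tilde\sigma^j$. Part (a) for $F_1/F$ shows that $\theta_{F_1}$ occurs in $H^*(K'^{\Gamma_1},W_1)$. Since $N_{\Gamma_1}W_1\simeq N_\Gamma W$, part (a) follows by induction. The same argument with $W_1=W^{(\ell)}$ applies to (b).

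So assume $\Gamma=\langle\sigma\rangle$ has order $\ell$. Take $S$ so large that $E/F$ is unramified and $K'_v=G(\OO_{E_v})$ for $v\notin S$. Write $Y=Y_K$ and $Y'=Y_{K'}$.

\subsection{The fixed points}

\begin{lem}
The natural map $Y\to Y'$ identifies $Y$ with an open and closed subset of $Y'^\sigma$.
\end{lem}

\begin{proof}
Suppose $g_2=gg_1x$ with $g_i\in G(\A_F)$, $g\in G(E)$ and $x\in K'$. The archimedean components show that $g$ is fixed by $\sigma$. Hence $g\in G(F)$, and then $x\in K$. So the map is injective.

For $y\in Y'^\sigma$, the map $g\mapsto yg$ is a $\sigma$-equivariant homeomorphism from a small $\sigma$-stable neighborhood of $1$ in $G(E\otimes\R)$ onto a neighborhood of $y$. So it identifies a neighborhood of $1$ in $G(F\otimes\R)$ with a neighborhood of $y$ in $Y'^\sigma$. Thus $Y\to Y'^\sigma$ is a local homeomorphism, and every $G(F\otimes\R)$-orbit in $Y'^\sigma$ is open. The image of $Y$ is a union of orbits, and so is its complement.
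\end{proof}

\noindent For a $\sigma$-equivariant local system $\mathcal V$ of $k$-vector spaces on a space $X$, let $H^*_\sigma(X,\mathcal V)$ be the equivariant cohomology. It is the hypercohomology of $\langle\sigma\rangle$ with values in the cochains of $X$. We use the localization theorem of Smith theory in the following form. If $\sigma$ acts smoothly on a manifold $X$, then
\begin{equation}\label{smith}
H^i_\sigma(X,\mathcal V)\overset{\sim}{\longrightarrow}H^i_\sigma(X^\sigma,\mathcal V)\qquad\text{for }i>\dim X.
\end{equation}
Indeed, $X$ has an equivariant triangulation with $X^\sigma$ as a subcomplex [Ill]. The relative simplicial cochains are coinduced $k[\sigma]$-modules, placed in degrees at most $\dim X$. So their hypercohomology vanishes above $\dim X$.

\subsection{Hecke operators on equivariant cohomology}

Let $V'$ be a weight of $K'$ together with an extension to $K'\rtimes\langle\sigma\rangle$. Then $\sigma$ acts on $\mathcal C(K',V')$ by $(\sigma f)(s)=\sigma f(\sigma^{-1}s)$, and $\T_E^\sigma$ acts on $H^*_\sigma(Y',V')$. Likewise $\sigma$ acts on $\mathcal C(K,V')$, through the coefficients only, and $\T_F$ acts on $H^*_\sigma(Y,V')$. These groups are finite-dimensional in each degree.

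\begin{prop}
Suppose an eigensystem $\eta$ occurs in $H^i_\sigma(Y,V')$ for some $i>\dim Y'$. Then the eigensystem $\eta'$ of $\T_E$ defined by $\eta'^{\,\ell}=\eta_E$ occurs in $H^*(K',V')$.
\end{prop}

\begin{proof}
By \eqref{smith} and Lemma 5, the restriction map
$$
\res:H^i_\sigma(Y',V')\to H^i_\sigma(Y,V')
$$
is surjective. We claim that in this degree
\begin{equation}\label{brauer}
\res\circ\phi=\Br(\phi)\circ\res\qquad\text{for all }\phi\in\T_E^\sigma.
\end{equation}
By linearity we may take $\phi$ to be the characteristic function of a finite subset $D\subset G(\A_E^S)/K'^S$ which is stable under $K'^S$ and $\sigma$. By \eqref{lang}, $\Br(\phi)$ is the characteristic function of $D^\sigma$. Put $D_0=D\smallsetminus D^\sigma$, and consider
$$
X=\big(G(F)\backslash G(\A_F)\times D_0\big)/K,
$$
where $x\in K$ acts by $(g,\delta)\mapsto(gx,x^{-1}\delta)$. This is a finite covering of $Y$ with fiber $D_0$, and $\sigma$ acts freely on each fiber. On cochains,
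$$
\big((\res\circ\phi-\Br(\phi)\circ\res)f\big)(s)=\sum_{\delta\in D_0}f(s\delta).
$$
This is a composite of two $\sigma$-equivariant chain maps. The first sends $f$ to the cochain $(s,\delta)\mapsto f(s\delta)$ on $X$, and the second sums over the fibers of $X\to Y$. But $H^i_\sigma(X,V')=0$ by \eqref{smith}. This proves \eqref{brauer}.

It follows that $\eta\circ\Br$ is a character of $\T_E^\sigma$ occurring in $H^i_\sigma(Y',V')$. Consider the spectral sequence
$$
H^a(\langle\sigma\rangle,H^b(K',V'))\Longrightarrow H^{a+b}_\sigma(Y',V').
$$
As a $\T_E^\sigma$-module, each term on the left is a subquotient of $H^b(K',V')$. So $\eta\circ\Br$ occurs in $H^*(K',V')$. The commutative algebra $\T_E$ has a common eigenvector in the corresponding eigenspace. Let $\eta'$ be its eigensystem, so that $\eta'=\eta\circ\Br$ on $\T_E^\sigma$.

Any $\phi\in\T_E$ is a root of the polynomial $\prod_j(t-\sigma^j\phi)\in\T_E^\sigma[t]$. All its coefficients other than the first and the last are traces. Applying $\eta'$ and using Lemma 4, we get
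$$
\eta'(\phi)^\ell=\eta\Big(\Br\prod_j\sigma^j\phi\Big)=\eta_E(\phi).\qedhere
$$
\end{proof}

\subsection{The two kinds of weights}

\begin{proof}[Proof of Theorem 1(b)]
Take $V'=W$, with $\sigma$ acting as the identity. The hypothesis says that this is a representation of $K'\rtimes\langle\sigma\rangle$. Then
$$
H^i_\sigma(Y,V')={\bigoplus}_aH^a(K,W)\otimes H^{i-a}(\langle\sigma\rangle,k).
$$
So $\theta$ occurs here for all large $i$. By Proposition 3, an eigensystem $\eta'$ with $\eta'^{\,\ell}=\theta_E$ occurs in weight $W$. Hence $\theta_E$ occurs in weight $W^{(\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem 1(a)]
Take $V'=N_\Gamma W$, with $\sigma$ permuting the factors cyclically. Put $V=W|_K$. As a representation of $K\times\langle\sigma\rangle$ we have $V'=V^{\otimes\ell}$. By Proposition 3 it suffices to show that $\theta^\ell$ occurs in $H^i_\sigma(Y,V^{\otimes\ell})$ for $i>\ell\dim Y=\dim Y'$.

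For $b>0$, the group $H^b(\langle\sigma\rangle,V^{\otimes\ell})$ is one of the two Tate cohomology groups. The map $v\mapsto v^{\otimes\ell}$ identifies each of them with $V^{(\ell)}$, naturally in $V$. Indeed this map is additive modulo traces. Also, if $(v_j)$ is a basis of $V$, then $V^{\otimes\ell}$ is the direct sum of the lines spanned by the $v_j^{\otimes\ell}$ and a free $k[\sigma]$-module. So in the $\T_F$-equivariant spectral sequence
$$
E_2^{a,b}=H^a\big(K,H^b(\langle\sigma\rangle,V^{\otimes\ell})\big)\Longrightarrow H^{a+b}_\sigma(Y,V^{\otimes\ell}),
$$
the terms of total degree $i$ add up to $H^*(K,V^{(\ell)})$. The eigensystem $\theta^\ell$ occurs in this space, whose dimension is $\beta=\dim H^*(K,V)$. We show that these terms all survive, by checking that $H^i_\sigma(Y,V^{\otimes\ell})$ also has dimension $\beta$.

Let $\sigma$ act on $Y^\ell$ by cyclic permutation. The fixed locus is the diagonal, so \eqref{smith} gives
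$$
H^i_\sigma(Y,V^{\otimes\ell})\simeq H^i_\sigma(Y^\ell,V^{\boxtimes\ell}).
$$
The cellular chain complex of $Y^\ell$, with the dual coefficients, is the $\ell$th tensor power of that of $Y$. By Steenrod's computation of cyclic extended powers [May, Lemmas 1.1 and 1.3], we may replace the latter complex by its homology. So the right-hand side is the hypercohomology of $\langle\sigma\rangle$ with values in $H^*(K,V)^{\otimes\ell}$, with zero differential. This graded module is a sum of $\beta$ trivial lines and a free module, all in degrees less than $i$. Its hypercohomology in degree $i$ therefore has dimension $\beta$.
\end{proof}

\noindent We return to an arbitrary $\ell$-extension $E/F$.

\begin{cor}
Let $K'^\ell$ be $\Gamma$-stable, with group of fixed points $K^\ell$. If $\theta$ occurs with tame level $K^\ell$ and central character $\omega$, then $\theta_E$ occurs with tame level $K'^\ell$ and central character $\omega\circ N_{E/F}$.
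\end{cor}

\begin{proof}
Take $K'_\ell=C_E\times U'$, where $U'$ is a $\Gamma$-stable open pro-$\ell$ subgroup. Its group of fixed points is $C_F\times U'^\Gamma$. Let $W$ be a character of $C_E$ extending $\omega$. Then $N_\Gamma W=\omega\circ N_{E/F}$, and Theorem 1(a) applies.
\end{proof}

\section{Congruences}

We will use the following remark twice. Suppose $y\in G(\A_E^f)$ is supported at the places above $S$. Then right translation by $y$ identifies the cohomology at level $yK'y^{-1}$ with the cohomology at level $K'$, compatibly with $\T_E$. The weight is transported by conjugation.

\subsection{The level away from $\ell$}

We prove a form of Theorem A with no splitting conditions.

\begin{thm}
Let $\Sigma$ be a finite set of finite places $w\nmid\ell$, at each of which $G$ has a reductive model and $K_w$ is an Iwahori subgroup. Let $E/F$ be an $\ell$-extension with group $\Gamma$, with ramification index greater than $h$ at each $w\in\Sigma$. Let $K'$ be a $\Gamma$-stable level which equals $G(\OO_{E_w})$ at each $w\in\Sigma$, and whose group of fixed points agrees with $K$ away from $\Sigma$. Let $W$ be a weight of $K'$. If $\theta$ occurs in $H^*(K,W|_{K_\ell})$, then $\theta_E$ occurs in $H^*(K',N_\Gamma W)$.
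\end{thm}

\begin{proof}
All Iwahori subgroups of $G(F_w)$ are conjugate, so we may assume $K_w$ is the group $I$ of Section 2. For each $w\in\Sigma$ and each place $\tilde w$ of $E$ above it, replace $K'_{\tilde w}$ by its conjugate from Proposition 1. Use the same $\mu$ for all $\tilde w|w$. These conjugates do not depend on the uniformizers, so the resulting level $K''$ is $\Gamma$-stable.

By Proposition 1, $K$ is normal in $K''^\Gamma$, and the quotient is an $\ell$-group. By Lemma 3(b), $\theta$ occurs in $H^*(K''^\Gamma,W)$. By Theorem 1(a), $\theta_E$ occurs in $H^*(K'',N_\Gamma W)$. This space is isomorphic to $H^*(K',N_\Gamma W)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Above $R$, let $K'$ be the product of $[E:F]$ copies of $K_R$. At all other places $v$, let $K'_v=G(\OO_{E_v})$. Let $W$ be the pullback of $V$ from one of the copies of $K_\ell$. Then $N_\Gamma W=V^{\boxtimes[E:F]}$, and Theorem 2 gives the first assertion.

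For the existence of $E$, let $R'$ be a finite set of places disjoint from $\Sigma$, containing $R$ and the infinite places. For $w\in\Sigma$, every finite extension of $F_w$ contains the $\ell$th roots of unity, and so has a ramified cyclic extension of degree $\ell$. The Grunwald--Wang theorem [AT, Chapter X] provides cyclic extensions of prime degree with prescribed completions at finitely many places. Choose $a$ with $\ell^a>h$. We can then build a tower of $a$ cyclic extensions of degree $\ell$, each ramified at all places above $\Sigma$ and split at all places above $R'$. Its Galois closure $E$ is an $\ell$-extension with the required local behavior.

To make $E$ linearly disjoint from a finite Galois extension $L/F$, include in $R'$ places whose Frobenius elements meet every conjugacy class of $\Gal(L/F)$.
\end{proof}

\subsection{The weight and the level at $\ell$}

We prove Theorem B for a larger class of weights. Let $V$ be \emph{any} nonzero finite-dimensional representation of $\prod_{v'|\ell}G(\F_{v'})$, with $v'$ running over the places of $F_m$, on which $C_{F_m}$ acts by $\omega\circ N_{F_m/F}$.

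\begin{proof}[Proof of Theorem B]
We first choose $m_0$. For $v|\ell$, view $\mathcal G_v=\Gal(F_v\Q_\infty/F_v)$ as a subgroup of $\Gal(\Q_\infty/\Q)\simeq\Z_\ell$. Its inertia subgroup is open. By local class field theory, the ramification group $\mathcal G_v^{2h}$ in the upper numbering is the image of $1+\p_v^{2h}$, so it is open too. Choose $j$ with
$$
\Gal(\Q_\infty/\Q_j)\subset\mathcal G_v^{2h}\qquad\text{for all }v|\ell,
$$
and then choose $m_0$ with $\ell^{m_0-j}\geq2h^2$.

Let $m\geq m_0$. Put $E=F_m$ and $\Gamma=\Gal(F_m/F_j)$. Then $\Gamma$ has order $q=\ell^{m-j}$. At each place above $\ell$ it is contained in $\Gal(F_v\Q_m/F_v)^{2h}$, and hence in $\Gal(F_v\Q_m/F_v)_{2h}$. The lower numbering passes to subgroups. So $E/F_j$ is totally ramified at every place above $\ell$, and it satisfies the hypotheses of Proposition 2 there.

If $\ell>2h^2$ is unramified in $F$, we can take $j=1$ and $m_0=2$ instead. In that case $\Gal(F_v\Q_m/F_v\Q_1)$ is the ramification group with upper index $2$, whose lower index is $\ell+1\geq2h$. So the same conclusion holds.

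Let $K_j^\ell=(K'^\ell)^\Gamma$. By Corollary 1, $\theta_{F_j}$ occurs with tame level $K_j^\ell$ and central character $\omega_j=\omega\circ N_{F_j/F}$. Apply Proposition 2 at each place above $\ell$. This gives a $\Gamma$-stable group and a $\Gamma$-invariant homomorphism
$$
K'_\ell=y\,G(\OO_E\otimes\Z_\ell)\,y^{-1},\qquad r:K'_\ell\to\prod_{v'|\ell}G(\F_{v'}),
$$
such that $(K'_\ell)^\Gamma=C_{F_j}\times U$ with $U$ pro-$\ell$.

The residue fields of $E$ and $F_j$ above $\ell$ agree. So $C_E=C_{F_j}$, and $\omega\circ N_{E/F}=\omega_j^q$. Write $V=V_1^{(q)}$ and put $W=V_1\circ r$. Then $C_{F_j}$ acts on $W$ by $\omega_j$. By Lemma 3(c), $\theta_{F_j}$ occurs in
$$
H^*\big((K'_\ell)^\Gamma K_j^\ell,\,W\big).
$$
Since $r$ is $\Gamma$-invariant, Theorem 1(b) applies to $E/F_j$. It shows that $\theta_E$ occurs in $H^*(K'_\ell K'^\ell,V\circ r)$. Translation by $y$ identifies this space with $H^*(G(\OO_E\otimes\Z_\ell)K'^\ell,V)$.
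\end{proof}

\subsection{Level one and weight zero}

\begin{proof}[Proof of Theorem C(a)]
Let $\Sigma$ be the set of $w\nmid\ell$ with $K_w\neq G(\OO_w)$. Choose an $\ell$-extension $E_1/F$ with ramification index greater than $h$ at $\Sigma$, as in the proof of Theorem A. Let $K'_\ell=C_{E_1}\times U'$ as in Corollary 1, and let $K'_v=G(\OO_{E_{1,v}})$ for $v\nmid\ell$. Since $\omega=1$, Lemma 3(c) shows that the hypothesis of Theorem 2 holds with $W=k$. So $\theta_{E_1}$ occurs with tame level one and trivial central character. Now apply Theorem B over $E_1$ to the trivial Serre weight, and take $E=E_1\Q_m$.
\end{proof}

\begin{proof}[Proof of Theorem C(b)]
Let $\pi$ be the given representation. By [Cl1, \S3.5], if $\pi_f^K\neq0$ then $\pi$ contributes to the cohomology at level $K$ with coefficients in an algebraic representation. Choosing a $K_\ell$-stable lattice and reducing, we see that $\theta$ occurs at level $K$ in some weight. The same applies to any regular algebraic cuspidal base change of $\pi$.

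Let $S_0$ consist of the places above $\ell$ and the finite places where $\pi$ is ramified. For each $v\in S_0$ choose a finite Galois extension $L_v/F_v$ such that:
\begin{itemize}
\item the Weil--Deligne representation of $\pi_v$ is trivial on the inertia group of $L_v$,
\item $L_v$ contains the $\ell$th roots of unity,
\item $\chi_\theta\circ N_{L_v/F_v}$ is trivial.
\end{itemize}
Each $L_v/F_v$ is a tower of cyclic extensions of prime degree. We realize these steps globally by the Grunwald--Wang theorem, treating one $v$ at a time. At each step we prescribe the same completion at all places above $v$, and we let all other places above $S_0$ and $\infty$ split. We also make the step ramified at an auxiliary place where the current representation is unramified. Then the representation is not isomorphic to its twist by a non-trivial character of that step, so its base change is cuspidal [AC, Chapter 3, Theorems 4.2 and 5.1].

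We obtain a tower $E_0/F$ and a regular algebraic cuspidal base change $\pi_{E_0}$, with mod $\ell$ eigensystem $\theta_{E_0}$. Local base change corresponds to restriction of parameters [HT, Lemma VII.2.6]. So $\pi_{E_0}$ is Iwahori-spherical above $S_0$ and unramified elsewhere. The places above $S_0$ which are prime to $\ell$ have norm $\equiv1\pmod\ell$. Finally $\chi_{\theta_{E_0}}=\chi_\theta\circ N_{E_0/F}$ is trivial above $\ell$, so $\theta_{E_0}$ has central character $\omega=1$. Part (a) now applies over $E_0$.
\end{proof}

\section{Lifts to characteristic zero}

\subsection{Groups compact at infinity}

Let $F$ be totally real, and let $G_\infty$ be connected and compact modulo its center. Examples are the definite unitary groups, and the inner forms of $\GSp_{2n}$ used in [Sor]. Let $\xi$ be an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}G$. Let $\Lambda$ be a $K_\ell$-stable lattice in its dual, over the ring of integers of a large finite extension of $\Q_\ell$, and put $\bar\Lambda=\Lambda\otimes k$.

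The module $H^0(K,\Lambda)$ is a space of algebraic modular forms [Gro]. After extending scalars to $\C$, it is the sum of the $\pi_f^K$ over the automorphic representations with $\pi_\infty=\xi$, counted with multiplicity. Put $Z_K=Z(F)\cap K$. For $g\in G(\A_F^f)$ the group
$$
\Delta_g=\big(G(F)\cap gKg^{-1}\big)/Z_K
$$
is a finite subgroup of $G^{\mathrm{ad}}(F)$.

\begin{lem}
Suppose $Z_K$ acts trivially on $\Lambda$, and every $\Delta_g$ has order prime to $\ell$. If $\theta$ occurs in $H^*(K,\bar\Lambda)$, then it is the reduction of the eigensystem of an automorphic representation $\pi$ with $\pi_\infty=\xi$ and $\pi_f^K\neq0$.
\end{lem}

\begin{proof}
The central subgroup $Z_K$ is finitely generated, and it acts trivially on $\mathcal A=\mathcal A(K,\bar\Lambda)$. Consider the spectral sequence
$$
H^a(G(F)/Z_K,\mathcal A)\otimes H^b(Z_K,k)\Longrightarrow H^{a+b}(G(F),\mathcal A).
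$$
By Shapiro's lemma, the first factor is a sum of groups $H^a(\Delta_g,\bar\Lambda)$, so it vanishes for $a>0$. By Lemma 2, $\theta$ occurs in $H^0(K,\bar\Lambda)$. Taking $\Delta_g$-invariants is exact, so $H^0(K,\bar\Lambda)=H^0(K,\Lambda)\otimes k$. Now apply the lifting lemma of Deligne and Serre [DS, Lemme 6.11].
\end{proof}

\begin{cor}
Let $\pi$ be an automorphic representation of $G$ with $\pi_\infty=\xi$ and $\pi_f^K\neq0$, and let $\theta$ be its mod $\ell$ eigensystem. Let $\Sigma$, $R$ and $E$ be as in Theorem A, with $E$ totally real. Assume that for some finite place $u\nmid\ell$ split in $E$, the image of $K_u$ in $G^{\mathrm{ad}}(F_u)$ has no element of order $\ell$. Then there is an automorphic representation $\widetilde\pi$ of $G$ over $E$ such that:
\begin{itemize}
\item the mod $\ell$ eigensystem of $\widetilde\pi$ is $\theta_E$,
\item $\widetilde\pi_\infty=\xi^{\boxtimes[E:F]}$, and $\widetilde\pi$ has vectors fixed by the copies of $K_R$ above $R$,
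\item $\widetilde\pi$ is unramified at all other finite places, including those above $\Sigma$.
\end{itemize}
\end{cor}

\begin{proof}
The eigensystem $\theta$ occurs in $H^0(K,\bar\Lambda)$. By Theorem A, $\theta_E$ occurs in $H^*(K',\bar\Lambda')$, where $\Lambda'=\Lambda^{\boxtimes[E:F]}$ and $K'$ is the level described there. We check the hypotheses of Lemma 6 over $E$. The groups $\Delta_g$ have order prime to $\ell$, by the condition at $u$. The group $Z_K$ acts on $\Lambda$ by scalars, and these are trivial because $H^0(K,\Lambda)\neq0$.

An element $z\in Z_{K'}$ acts on $\Lambda'$ by the scalar by which $N_{E/F}(z)$ acts on $\Lambda$. This norm lies in $Z_K$, since $Z(\OO_w)$ is contained in every Iwahori subgroup for $w\in\Sigma$. So $Z_{K'}$ acts trivially on $\Lambda'$.
\end{proof}

\subsection{Crystalline lifts}

We need two known results on definite unitary groups. Let $L$ be an imaginary CM field with maximal totally real subfield $F$, such that all places of $F$ above $\ell$ split in $L$. Let $G$ be a totally definite unitary group in $n$ variables for $L/F$. Choosing a place $\tilde v$ of $L$ above each $v|\ell$ identifies $G(F_v)$ with $\GL_n(L_{\tilde v})$.

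\begin{itemize}
\item[(1)] \emph{Galois representations} ([Gue], [EGH, Theorem 7.2.1]). Each automorphic representation $\pi$ of $G$ has an associated semisimple representation $r_\pi:\Gal(\bar\Q/L)\to\GL_n(\bar\Q_\ell)$. It matches the Hecke eigenvalues of $\pi$ at almost all split places. If $\pi$ is unramified above $\ell$, then $r_\pi$ is crystalline at each $\tilde v$. With suitable conventions, its Hodge--Tate weights are obtained by adding $(n-1,\dots,1,0)$ to the highest weights of the coefficient system.

\item[(2)] \emph{Globalization} ([EG2, Theorem 1.2.3 and Corollary 6.4.7], in the setting of [EG1, \S5]). Suppose $\ell\nmid2n$, and let $\bar\rho:\Gal(\bar M/M)\to\GL_n(k)$ be continuous. Then there are $L$, $G$ and places $\tilde v$ as above, with $L_{\tilde v}\simeq M$ for all $v|\ell$, and an automorphic representation $\pi$ of $G$, such that $\bar r_\pi$ is irreducible and restricts to $\bar\rho$ at each $\tilde v$.
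\end{itemize}

\begin{proof}[Proof of Theorem D]
The condition on the determinant is clearly necessary. For the converse, choose $L$, $G$ and $\pi$ by (2), and let $\theta$ be the mod $\ell$ eigensystem of $\pi$. Here $h=n$, and $F_v\simeq M$ for all $v|\ell$. So the integer $m_0$ of Theorem B depends only on $M$ and $n$.

Let $m\geq m_0$ and $E=F_m$. All completions of $E$ above $\ell$ are isomorphic to $M_m$. Choose a Galois-stable tame level $K'^\ell$ over $E$ which is torsion-free at one place, and is so small that $\pi$ has nonzero vectors fixed by $K'^\ell\cap G(\A_F^f)$. Put $K'=G(\OO_E\otimes\Z_\ell)K'^\ell$. The groups $G(E)\cap gK'g^{-1}$ are finite and torsion-free, hence trivial. So Lemma 6 applies at level $K'$ to every lattice.

Let $\F$ be the residue field of $M_m$. For a regular Hodge type $H$, define
$$
\psi_H:\F^*\to k^*,\qquad\psi_H(x)={\prod}_\tau\bar\tau(x)^{|H_\tau|}.
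$$
Every character of $\F^*$ is of this form. Let $\Lambda_H$ be the lattice given by an integral model of the algebraic representation which corresponds to $H$ under (1). Then $\GL_n(\OO_{M_m})$ acts on $\bar\Lambda_H$ through $\GL_n(\F)$. The central character is $\psi_H$ times a character independent of $H$. So for each place $v'|\ell$ of $E$ there is a character $\psi_{v'}$ with this property: the central character of $\bar\Lambda_H$ is the $v'$-component of $\omega\circ N_{E/F}$ if and only if $\psi_H=\psi_{v'}$. Here $\omega$ is a fixed central character with which $\theta$ occurs.

Fix one place $v'$, and let $H$ be any type with $\psi_H=\psi_{v'}$. At the other places above $\ell$ choose types satisfying the analogous condition. Let $\Lambda$ be the tensor product of the corresponding lattices. By Theorem B, in the form proved in Section 5.2, $\theta_E$ occurs in $H^*(K',\bar\Lambda)$. By Lemma 6 it comes from an automorphic representation $\widetilde\pi$ which is unramified above $\ell$. By (1), $r_{\widetilde\pi}$ is crystalline of type $H$ at the place of $LE$ lying above both $v'$ and $\tilde v$.

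By the Chebotarev density theorem, the semisimplified reduction of $r_{\widetilde\pi}$ is the restriction of $\bar r_\pi$ to $\Gal(\bar\Q/LE)$. This restriction is irreducible. Otherwise, since $LE/L$ is cyclic, Clifford theory would show that $\bar r_\pi$ is induced from a proper subgroup of $\ell$-power index, whereas $\ell\nmid n$. So any stable lattice in $r_{\widetilde\pi}$ gives a crystalline lift of $\bar\rho|_{\Gal(\bar M/M_m)}$ of type $H$.

It remains to compare the condition $\psi_H=\psi_{v'}$ with the condition in the theorem. Crystalline characters with given Hodge--Tate weights exist, and are unique up to unramified twist. For the weights $(|H_\tau|)$, the reduction of such a character on inertia corresponds by class field theory to $\psi_H^{\pm1}$, with a sign fixed by the conventions [GHS, Lemma 5.1.6]. So the condition in the theorem says $\psi_H=\psi$, for one character $\psi$ determined by $\det\bar\rho$.

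Some $H$ satisfies $\psi_H=\psi_{v'}$. For this $H$ we have just constructed a lift, so $\psi_H=\psi$. Therefore $\psi=\psi_{v'}$, and the two conditions agree.
\end{proof}

\begin{thebibliography}{BGGT}

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[AT]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem[BGGT]{BGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.

\bibitem[Boy]{Boy} P. Boyer, \emph{Level lowering: a Mazur principle in higher dimension}, arXiv:1908.07073.

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

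\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Cl1]{Cl1} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Cl2]{Cl2} L. Clozel, \emph{Formes modulaires sur la $\Z_p$-extension cyclotomique de $\Q$}, Pacific J. Math. 268 (2014).

\bibitem[DS]{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'ENS 7 (1974).

\bibitem[EG1]{EG1} M. Emerton and T. Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[EG2]{EG2} M. Emerton and T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.

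\bibitem[EGH]{EGH} M. Emerton, T. Gee and F. Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

\bibitem[Fu]{Fu} H. Fu, \emph{Level lowering for $\mathrm{GU}(1,2)$}, arXiv:2211.06673.

\bibitem[Gee]{Gee} T. Gee, \emph{Automorphic lifts of prescribed types}, Math. Ann. 350 (2011).

\bibitem[GG]{GG} T. Gee and D. Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. 161 (2012).

\bibitem[GHS]{GHS} T. Gee, F. Herzig and D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).

\bibitem[Gro]{Gro} B. Gross, \emph{Algebraic modular forms}, Israel J. Math. 113 (1999).

\bibitem[Gue]{Gue} L. Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).

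\bibitem[Hel]{Hel} D. Helm, \emph{Mazur's principle for $U(2,1)$ Shimura varieties}, arXiv:math/0606731.

\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[Ill]{Ill} S. Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. 233 (1978).

\bibitem[IM]{IM} N. Iwahori and H. Matsumoto, \emph{On some Bruhat decomposition and the structure of the Hecke rings of $p$-adic Chevalley groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[LLLM]{LLLM} D. Le, B. V. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[May]{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, in Lecture Notes in Math. 168, Springer, 1970.

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{On tamely ramified $\mathcal G$-bundles on curves}, arXiv:2209.13457.

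\bibitem[Rib]{Rib} K. Ribet, \emph{On modular representations of $\Gal(\bar\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).

\bibitem[Sch]{Sch} M. Schein, \emph{Weights in Serre's conjecture for Hilbert modular forms: the ramified case}, Israel J. Math. 166 (2008).

\bibitem[Sor]{Sor} C. Sorensen, \emph{Potential level-lowering for $\GSp(4)$}, arXiv:0804.0588.

\bibitem[SW]{SW} C. Skinner and A. Wiles, \emph{Base change and a problem of Serre}, Duke Math. J. 107 (2001).

\bibitem[Tit]{Tit} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, 1979.

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[vH]{vH} P. van Hoften, \emph{A geometric Jacquet--Langlands correspondence for paramodular Siegel threefolds}, arXiv:1906.04008.

\bibitem[Wan]{Wan} H. Wang, \emph{Level lowering on Siegel modular threefold of paramodular level}, arXiv:1910.07569.

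\end{thebibliography}

\end{document}
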